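\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newcommand{\BR}{{\mathbb R}}
\newcommand{\HH}{{\cal H}}
\newcommand{\II}{{\cal I}}
\newcommand{\MM}{{\cal M}}
\newcommand{\fch}{{\mathbf 1}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Concentration of entropy dissipation for multidimensional
scalar conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study bounded entropy solutions of scalar conservation laws in
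$d$ space dimensions with a smooth flux of finite type, for instance
an analytic genuinely nonlinear flux. We show that for $d\le3$ the
entropy dissipation measure is concentrated on the $d$-rectifiable
jump set of the solution. For these fluxes and dimensions this
settles the concentration problem of De Lellis, Otto and
Westdickenberg, and shows that Vol'pert's formula for the entropy
production holds without any assumption of bounded variation. For
arbitrary $d$ we show that the dissipation is concentrated on a set
of Hausdorff dimension at most $d$.
\end{abstract}

\section{Introduction}

Our purpose is to determine where a bounded entropy solution of the
conservation law
\begin{equation}
\label{eq1.1} \dv A(u)=0\quad\mbox{in }\Omega\subset\BR^n,\quad n\ge2,
\end{equation}
dissipates entropy. The equation $\partial_tu+\dv_xf(u)=0$ in $d$
space dimensions corresponds to $n=d+1$ and $A(v)=(v,f(v))$. We
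assume that $A:\BR\rightarrow\BR^n$ is smooth and of finite type,
i.e.
\begin{equation}
\label{eq1.2} \mbox{the vectors $A'(v),A''(v),A'''(v),\dots$ span
$\BR^n$ for every $v\in\BR$}.
\end{equation}
For analytic $A$ this is just genuine nonlinearity: $\xi\cdot A'$
does not vanish identically for any $\xi\neq0$. The model example is
the multidimensional Burgers equation, whose flux is
\begin{equation}
\label{eq1.3} \Gamma(v)=(v,v^2/2!,\dots,v^n/n!).
\end{equation}

A weak solution of (\ref{eq1.1}) is an entropy solution in the sense
of Kruzhkov \cite{Kr} if $\nu_k=-\dv A(u\vee k)$ is a non-negative
measure for each $k\in\BR$. The measure $\mu=\int\nu_k\,dk$ is called
the entropy dissipation. If $u$ has bounded variation, then by
Vol'pert's chain rule \cite{Vo} entropy is dissipated only in shocks.
More precisely, for $\Phi\in C^2(\BR)$ and $\Psi'=\Phi'A'$,
\begin{equation}
\label{eq1.4} \dv\Psi(u)=(\Psi(u^+)-\Psi(u^-))\cdot{\bf n}\,
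\HH^{n-1}|_J,
\end{equation}
where $J$ is the jump set of $u$, ${\bf n}$ is its normal and
$u^{\pm}$ are the traces. Bounded entropy solutions have some
fractional Sobolev regularity (see \cite{LPT}), but in general they
are not of bounded variation. Nevertheless, De Lellis, Otto and
Westdickenberg \cite{DOW} proved that they have a rectifiable jump set
$J$ with traces on both sides. The question left open in \cite{DOW}
(see also \cite{COW,Si}) is whether $\mu$ is concentrated on $J$, or
equivalently, whether (\ref{eq1.4}) remains true.

In one space dimension the answer is affirmative. This was proved in
\cite{DR} under a condition on the inflection points of the flux and
in \cite{BM} for every smooth flux (see also \cite{Ma} for solutions
of the Burgers equation with signed entropy production). For $d\ge2$
the best result known to us is due to Silvestre \cite{Si}. He showed
that $u$ is continuous at each point outside $J$ and that $\mu$
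vanishes outside the closure of $J$ (for continuous solutions see also
\cite{BBM,Da}). Since $J$ may be dense, this gives no bound on the
size of a set carrying $\mu$. In fact, for $d\ge2$ we know of no
earlier proof that $\mu$ is singular with respect to the Lebesgue
measure.

Our main result, Theorem \ref{th5.1}, says that under (\ref{eq1.2})
the measure $\mu$ is concentrated on $J$ if $d\le3$. Thus
(\ref{eq1.4}) holds for all bounded entropy solutions in two and
three space dimensions. For $d\ge4$ we do not settle the problem. We
prove, however, that in every dimension $\mu$ does not charge the set
of points at which $u$ is H\"older continuous with some positive
exponent, and that the remaining points form a set of Hausdorff
dimension at most $d$.

Our use of truncations resembles that of Klimsiak and
Rozkosz \cite{KR} for nonlocal equations with measure data. There
each truncation of a solution solves the equation up to a defect
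measure $\nu_k$ produced by the Meyer-It\^o formula. One then chooses
levels at which the total variation of $\nu_k$ is small, and recovers
the solution by treating the truncation as a solution of a linear
problem with a small error. For (\ref{eq1.1}) the truncation
$T_{k,l}u=(u\vee k)\wedge l$ satisfies
\begin{equation}
\label{eq1.5} \dv A(T_{k,l}u)=\nu_l-\nu_k.
\end{equation}
This identity underlies the kinetic formulation of \cite{LPT} and the
renormalized entropy solutions of \cite{BCW}. In the language of the
Meyer-It\^o formula, (\ref{eq1.4}) says that $\nu_k$ comes only from
jumps over the level $k$, with no counterpart of the local time.

In \cite{KR} the levels with small defect are the large ones. Here
they are the values which $u$ takes nearby. We deduce this in Section
\ref{sec3} from the term which is usually discarded in Kruzhkov's
doubling of variables (this term is also kept in \cite{Pe}). Between
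two consecutive levels with small defect, (\ref{eq1.5}) is almost a
linear transport equation with constant coefficients. Combining these
equations we show in Section \ref{sec4} that for $n\le4$ a solution
which looks like a shock at one scale has true jumps on a set of
substantial area. In Section \ref{sec5} we reduce general equations
to this situation by a covering argument and by the anisotropic
scaling used in \cite{SS,Si}.

\section{Preliminaries}
\label{sec2}

All our statements are local, so we assume that $\Omega$ is bounded
and open. By $B_r(x)$ we denote open balls, $B_r=B_r(0)$, and $|E|$
is the Lebesgue measure of $E$. For a measure $\nu$ we write
$\nu(\phi)=\int\phi\,d\nu$. We fix a smooth probability density
$\varphi$ supported in $B_1$ and put
$\varphi_\lambda=\lambda^{-n}\varphi(\cdot/\lambda)$. Suprema, infima
and oscillations of $u$ are the essential ones.

\subsection{Fluxes of finite type}

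Let $a=A'$. We consider solutions with $|u|\le M$ and put
$I=[-M-1,M+1]$. By (\ref{eq1.2}) and compactness there are $p\ge2$
and $\Lambda\ge1$ such that
\begin{equation}
\label{eq2.1} \|A\|_{C^{p+1}(I)}\le\Lambda,\qquad
\max_{1\le i\le p}|\xi\cdot A^{(i)}(v)|\ge\Lambda^{-1},\quad
v\in I,\ |\xi|=1.
\end{equation}
In Sections \ref{sec2} and \ref{sec3} the positive constants $c,C$
depend only on $n,M,p,\Lambda$ and, when they occur, on the sets
$V\Subset\Omega$. In particular, they are uniform for fluxes
sufficiently close to $\Gamma$ in $C^{n+1}(I)$.

Recall that if $i\ge1$ and $|h^{(i)}|\ge1$ on an interval, then
$|\{|h|\le\delta\}|\le C_i\delta^{1/i}$ (see, e.g., \cite{CCW}). For
given $\xi$ we can split $I$ into at most $C$ intervals, on each of
which one of the derivatives in (\ref{eq2.1}) has modulus at least
$1/(2\Lambda)$. Hence for $|\xi|=1$, $\delta>0$ and $[k,l]\subset I$,
\begin{equation}
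\label{eq2.2} |\{v\in I:|\xi\cdot a(v)|\le\delta\}|\le
C\delta^{1/p},\qquad \osc_{[k,l]}\xi\cdot A\ge c(l-k)^p.
\end{equation}

The Wronskian $W=\det(A',\dots,A^{(n)})$ has only isolated zeros.
Indeed, by (\ref{eq1.2}), after a linear change of coordinates the
components of $a$ vanish at a given $v_0$ to finite orders
$m_1<\dots<m_n$. Then
$W(v)=(b+o(1))(v-v_0)^{\sum m_i-n(n-1)/2}$, where $b$ is a non-zero
multiple of the Vandermonde determinant of $m_1,\dots,m_n$.

\subsection{Entropy solutions and their truncations}

\begin{definition}
We say that $u\in L^\infty(\Omega)$ is an entropy solution of
(\ref{eq1.1}) if $\dv A(u)=0$ in the sense of distributions and
$\nu_k=-\dv A(u\vee k)$ is a non-negative Radon measure on $\Omega$
for every $k\in\BR$. We put $\mu=\int_\BR\nu_k\,dk$.
\end{definition}

From now on a solution means an entropy solution with $|u|\le M$.
Translations and dilations of the variable $x$ map solutions to
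solutions. With $\chi_v=\fch_{\{u>v\}}$, identity (\ref{eq1.5}) reads
\begin{equation}
\label{eq2.3} \dv\int_k^la(v)\chi_v\,dv=\nu_l-\nu_k,\quad k<l.
\end{equation}
The measure $\nu_k$ vanishes on every open set on which $u\le k$ a.e.
or $u\ge k$ a.e. For non-negative $\phi\in C^\infty_c(\Omega)$ we have
$\nu_k(\phi)=\int(A(u\vee k)-A(k))\cdot\nabla\phi\,dx$, so
\begin{equation}
\label{eq2.4} \nu_k(\phi)\le C\int(u-k)^+|\nabla\phi|\,dx,\qquad
|\nu_k(\phi)-\nu_l(\phi)|\le C|k-l|\,\|\nabla\phi\|_{L^1}.
\end{equation}
In particular, $k\mapsto\nu_k(V)$ is lower semicontinuous for open
$V$, and
\begin{equation}
\label{eq2.5} \mu(B_r(x))\le C(\osc_{B_{2r}(x)}u)^2r^{n-1}
\quad\mbox{if }B_{2r}(x)\subset\Omega.
\end{equation}

We set
\[
\omega(x)=\lim_{r\rightarrow0}\osc_{B_r(x)}u,\qquad
J_\eta=\{x\in\Omega:\omega(x)\ge\eta\},\qquad
J=\bigcup_{\eta>0}J_\eta.
\]
By Corollary \ref{cor3.4} below, $J$ is the jump set of \cite{DOW}.
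We use a Borel version of $u$ which is equal to its Lebesgue value at
each Lebesgue point, and hence to its essential limit at each
$x\notin J$. If $x\notin J$ and $k\neq u(x)$, then $\nu_k$ vanishes
near $x$. Therefore for open $V\subset\Omega$ and Borel
$Y\subset\BR$,
\begin{equation}
\label{eq2.6} \mu(\{x\in V\setminus J:u(x)\in Y\})\le
\int_Y\nu_k(V)\,dk.
\end{equation}

\subsection{Two regularity estimates}

Part (i) of the next lemma is due to Lions, Perthame and Tadmor
\cite{LPT}, and part (ii) to Silvestre \cite{Si}. We include a proof
because we need constants which are uniform in the flux.

\begin{lemma}
\label{lem2.2} Let $s=1/(8p+1)$ and $q_0=16pn$.
\begin{enumerate}
\item[\rm(i)] If $u$ is a solution in $\Omega$, $V\Subset\Omega$ and
$|h|\le\frac12\dist(V,\partial\Omega)$, then
$\|u(\cdot+h)-u\|_{L^1(V)}\le C|h|^s$.
\item[\rm(ii)] If $u$ is a solution in $B_2$, $0<\eta\le1$ and
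$|\{u>k\}\cap B_2|\le c\eta^{q_0}$, then $u\le k+\eta$ a.e. in $B_1$.
The same is true with $u$ replaced by $-u$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k\in I$, let $\psi\in C^1_c((k,M+1))$ and let $\phi$ be a smooth
cut-off function supported in the domain of $u$. Put
\[
f_v=\phi\chi_v,\quad \bar f=\int\psi(v)f_v\,dv,\quad
Y=|\{u>k\}\cap{\rm supp}\,\phi|,\quad
\Theta=\|\psi\|_{C^1}\|\phi\|_{C^1}.
\]
By (\ref{eq2.3}), $a(v)\cdot\nabla f_v=\partial_vm_v+g_v$ with
$m_v=\phi\nu_v$ and $g_v=\chi_va(v)\cdot\nabla\phi$. For $v$ in the
support of $\psi$ we have $\|f_v\|^2_{L^2}\le Y$ and, by
(\ref{eq2.4}), $\|m_v\|_{TV}+\|g_v\|_{L^1}\le C\|\phi\|_{C^1}Y$. For
$\lambda\ge1$, in the sense of distributions,
\[
\bar f=\int\!\!\int_0^\infty\psi(v)e^{-\lambda t}
(\lambda f_v+\partial_vm_v+g_v)(\cdot-ta(v))\,dt\,dv.
\]
Integrating by parts in $v$ we get $\bar f=f^0+m^1+\dv m^2$, where
$f^0$ is the term containing $\lambda f_v$, and
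$\|m^i\|_{TV}\le C\Theta Y\lambda^{-i}$ for $i=1,2$. By (\ref{eq2.2}),
\[
\int_I\frac{\lambda^2}{\lambda^2+(a(v)\cdot\xi)^2}\,dv\le
C(\lambda/|\xi|)^{1/p}.
\]
Let $S_N$ be the Fourier multiplier with symbol $\vartheta(\xi/N)$,
where $\vartheta\in C_c^\infty(B_2)$ and $\vartheta=1$ on $B_1$. Take
$\lambda=N^{3/4}$. By the Cauchy-Schwarz inequality in $v$ and
Plancherel's theorem,
$\|(S_{2N}-S_N)f^0\|_{L^2}\le C\Theta N^{-1/(8p)}Y^{1/2}$. Moreover,
$\|(S_{2N}-S_N)(m^1+\dv m^2)\|_{L^1}\le C\Theta N^{-1/2}Y$. Summing
over $N,2N,4N,\dots$ we obtain for each $N\ge1$ a decomposition
\begin{equation}
\label{eq2.7} \bar f=S_N\bar f+F+G,\quad
\|F\|_{L^1}\le C\Theta N^{-1/2}Y,\quad
\|G\|_{L^2}\le C\Theta N^{-1/(8p)}Y^{1/2}.
\end{equation}
(i) Take $k=-M-1$, $\psi=1$ on $[-M,M]$ and $\phi=1$ on the
$\frac12\dist(V,\partial\Omega)$-neighbourhood of $V$. There
$\bar f-u$ is constant, so by (\ref{eq2.7}) the norm in question is
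at most $C(N|h|+N^{-1/(8p)})$. We may assume that $0<|h|\le1$ and
take $N=|h|^{s-1}$.
\smallskip\\
(ii) We may assume that $|k|\le M$. Let $k_i=k+\eta(1-2^{-i})$,
$B^i=B_{1+2^{-i}}$ and $Y_i=|\{u>k_i\}\cap B^i|$. Choose $\psi\ge0$
of integral 1 supported in $(k_i,k_{i+1})$, and $\phi$ supported in
$B^i$ and equal to 1 on $B^{i+1}$, with $\Theta\le C8^i\eta^{-2}$.
Then $\bar f=1$ on $\{u>k_{i+1}\}\cap B^{i+1}$. If $Y_i>0$, we take
for $N$ a small multiple of $Y_i^{-1/n}$, so that
$|S_N\bar f|\le CN^nY_i\le1/3$. Here $N\ge1$, because $Y_i\le Y_0$ is
small. By (\ref{eq2.7}),
\[
Y_{i+1}\le3\|F\|_{L^1}+9\|G\|^2_{L^2}\le
C64^i\eta^{-4}Y_i^{1+1/(4pn)}.
\]
If $Y_0\le c\eta^{16pn}$, then by induction $Y_i\le64^{-4pni}Y_0$,
which proves the claim. Finally, $-u$ is a solution for the flux
$-A(-\cdot)$.
\end{proof}

\section{Levels with small defect}
\label{sec3}

For an open set $V\subset\Omega$ we put
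\[
\II(V)=\int_V\nu_{u(y)}(V)\,dy.
\]
The natural size of $\II(B_\rho(x))$ is $\rho^{2n-1}$. The following
lemma implies that it is much smaller for most $x$, even among the
points lying within distance $\rho$ of a shock.

\begin{lemma}
\label{lem3.1} Let $V\Subset\Omega$,
$\rho\le\frac14\dist(V,\partial\Omega)$ and let $S\subset B_\rho$ be
open. Then
\[
\int_V\nu_{u(y)}(y+S)\,dy\le C|S|\rho^s.
\]
\end{lemma}
\begin{proof}
The function $F(v,k)=A(v\vee k)-A(v\wedge k)$ is symmetric, and
$\dv F(u,k)=-2\nu_k$. Let $\phi$ be a cut-off function equal to 1 on
$V$ and supported within distance $\frac12\dist(V,\partial\Omega)$ of
$V$. Let $\varrho\in C_c^\infty(S)$, $0\le\varrho\le1$, and
$\psi(x,y)=\phi(y)\varrho(x-y)$. Then
\[
\int F(u(x),u(y))\cdot\nabla_x\psi\,dx
=2\int\psi(x,y)\,\nu_{u(y)}(dx),\qquad
\int F(u(x),u(y))\cdot\nabla_y\psi\,dy\ge0.
\]
We integrate in the remaining variables and add. Since
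$(\nabla_x+\nabla_y)\psi=\varrho(x-y)\nabla\phi(y)$, Lemma
\ref{lem2.2}(i) gives
\[
\int\!\!\int\psi(x,y)\,\nu_{u(y)}(dx)\,dy\le
C\int\!\!\int\varrho(h)|u(y+h)-u(y)||\nabla\phi(y)|\,dy\,dh
\le C|S|\rho^s.
\]
It remains to let $\varrho\uparrow\fch_S$.
\end{proof}

For a solution in $B_1$ and $\ve\in(0,1)$ we consider the closed set
of levels
\[
Z=\{v\in\BR:\nu_v(B_1)\le\ve\}
\]
and the condition
\begin{equation}
\label{eq3.1} |\{x\in B_1:u(x)\notin Z\}|\le\ve.
\end{equation}
By Chebyshev's inequality, (\ref{eq3.1}) holds if $\II(B_1)\le\ve^2$.

The next lemma says that a rapid passage of $u$ between two levels of
$Z$ forces approximate Rankine-Hugoniot and Oleinik conditions, with
one normal $\xi$ for all intermediate levels of $Z$. The cones of
directions used in its proof occur for exact two-valued shocks in
\cite{Se}.

\begin{lemma}
\label{lem3.2} Let $u$ be a solution in $B_1$ satisfying
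\mbox{\rm(\ref{eq3.1})}, and let $0<\lambda\le1/4$,
$\sqrt\ve\le c\lambda^{n+1}$. Assume that $k<l$ belong to $Z\cap I$,
$x,y\in B_{1/4}$ and
\begin{equation}
\label{eq3.2} (\fch_{\{u\ge l\}}*\varphi_\lambda)(x)\ge2/3,\qquad
(\fch_{\{u>k\}}*\varphi_\lambda)(y)\le1/3.
\end{equation}
Then there is a unit vector $\xi$ such that $\xi\cdot(y-x)<0$ and
the function $g=\xi\cdot(A-A(k))$ satisfies
\[
g\ge-\delta\mbox{ on }[k,l],\qquad |g|\le\delta\mbox{ on }
Z\cap[k,l],\qquad\mbox{where }\delta=C(|x-y|+\sqrt\ve).
\]
\end{lemma}
\begin{proof}
Put $\tau=\sqrt\ve$ and $h=y-x$. By (\ref{eq3.2}), $h\neq0$. If
$l-k<\tau$, we can take $\xi=-h/|h|$. Otherwise let $k_0=k$,
$k_{i+1}=\min(Z\cap[k_i+\tau,\infty))$, and let $N\ge1$ be the last
index with $k_N\le l$. Each point of $Z\cap[k,l]$ lies in
$[k_i,k_i+\tau)$ for some $i\le N$, and $l-k_N<\tau$. For $i<N$ put
\[
\ell_i=k_{i+1}-k_i,\qquad P_v=\chi_v*\varphi_\lambda,\qquad
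\bar P_i=\frac1{\ell_i}\int_{k_i}^{k_{i+1}}P_v\,dv.
\]
Thus $\bar P_i$ is the mollification of
$(T_{k_i,k_{i+1}}u-k_i)/\ell_i$, and
\begin{equation}
\label{eq3.3} \fch_{\{u>k\}}*\varphi_\lambda\ge\bar P_0\ge\dots
\ge\bar P_{N-1}\ge\fch_{\{u\ge l\}}*\varphi_\lambda.
\end{equation}
The estimates below hold pointwise in $B_{1/2}$. We always have
$|\nabla P_v|\le C/\lambda$. Since $[k_i+\tau,k_{i+1})$ does not meet
$Z$, for $v$ in this interval (\ref{eq3.1}) gives
$|\nabla(P_v-P_{k_i+\tau})|\le C\ve\lambda^{-n-1}$. Hence
\begin{equation}
\label{eq3.4} \int_{k_i}^{k_{i+1}}|\nabla(P_v-\bar P_i)|\,dv\le
2\int_{k_i}^{k_{i+1}}|\nabla(P_v-P_{k_i+\tau})|\,dv\le
C\tau\lambda^{-n-1}.
\end{equation}
By (\ref{eq2.3}), for $w\in[k_i,k_{i+1}]$,
\begin{equation}
\label{eq3.5} (A(w)-A(k_i))\cdot\nabla\bar P_i
=(\nu_w-\nu_{k_i})*\varphi_\lambda
-\int_{k_i}^wa(v)\cdot\nabla(P_v-\bar P_i)\,dv.
\end{equation}
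As $\nu_w\ge0$ and $\nu_{k_i}*\varphi_\lambda\le C\ve\lambda^{-n}$,
the right-hand side is at least $-C\tau\lambda^{-n-1}$. For
$w=k_{i+1}$ we also have $\nu_w*\varphi_\lambda\le C\ve\lambda^{-n}$,
and the integral does not change if we replace $a(v)$ by
$a(v)-a(k_i)$, which is bounded by $C\ell_i$. Dividing (\ref{eq3.5})
by $\ell_i\ge\tau$ we see that the vector
$b_i=(A(k_{i+1})-A(k_i))/\ell_i$ satisfies
$|b_i\cdot\nabla\bar P_i|\le C\tau\lambda^{-n-1}$. Consequently,
\begin{equation}
\label{eq3.6} m\cdot\nabla\bar P_i\ge-C\tau\lambda^{-n-1},\quad
m\in\conv\MM_i,
\end{equation}
where $\MM_i=\{b_i,-b_i\}\cup\{A(w)-A(k_i):w\in[k_i,k_{i+1}]\}$.

Let $\MM$ be the convex hull of $\bigcup_{i<N}\MM_i$. It is compact,
contains $0$, and $t_0\MM\subset B_{1/4}$ for a constant
$t_0\in(0,1]$. We claim that $h\notin t_0\MM$. Otherwise
$h=\sum_{i<N}t_im_i$ with $m_i\in\conv\MM_i$, $t_i\ge0$ and
$\sum t_i=t_0$. Go from $x$ to $y$ by the successive displacements
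$t_{N-1}m_{N-1},\dots,t_0'm_0$, where $t_0'$ denotes the coefficient
of $m_0$ in this sum. This path stays in $B_{1/2}$. Using
(\ref{eq3.6}) along its segments and (\ref{eq3.3}) at its vertices we
get $\bar P_0(y)\ge\bar P_{N-1}(x)-C\tau\lambda^{-n-1}$. This
contradicts (\ref{eq3.2}) if $c$ is small.

By separation there is a unit vector $\xi$ with
$\xi\cdot h<t_0\,\xi\cdot m$ for all $m\in\MM$. Thus $\xi\cdot h<0$
and $\xi\cdot m\ge-C|h|$ on $\MM$. In particular
$|\xi\cdot b_i|\le C|h|$, so $|g(k_i)|\le C|h|$ for $i\le N$. It
follows that $g\ge-C|h|$ on $[k,k_N]$. Since $g$ is Lipschitz and
each point of $[k_N,l]$ or of $Z\cap[k,l]$ is within $\tau$ of some
$k_i$, the lemma follows.
\end{proof}

\begin{lemma}
\label{lem3.3} There are constants $C_1,q_1$ with the following
property. If $0<\eta\le1$, $\rho=C_1\eta^{-p}\theta$,
$B_\rho(z)\subset\Omega$ and $\osc_{B_\theta(z)}u\ge\eta$, then
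$\mu(B_\rho(z))\ge c\eta^{q_1}\rho^{n-1}$.
\end{lemma}
\begin{proof}
We may assume that $z=0$ and $\rho=2$, so that
$\theta=2\eta^p/C_1\le1/8$. Put
\[
l=\sup_{B_\theta}u-2\eta/5,\qquad k=\inf_{B_\theta}u+2\eta/5.
\]
Then $l-k\ge\eta/5$. We apply Lemma \ref{lem2.2} to $u(\theta\,\cdot)$.
By part (ii), each of the sets $\{u>l+\eta/5\}\cap B_{2\theta}$ and
$\{u<k-\eta/5\}\cap B_{2\theta}$ has measure at least
$c\eta^{q_0}\theta^n$. By part (i), for $\lambda\le\theta$,
\[
\int_{B_{2\theta}}\int\varphi_\lambda(h)|u(x-h)-u(x)|\,dh\,dx\le
C\theta^n(\lambda/\theta)^s.
\]
Let $\lambda$ be a small multiple of $\theta\eta^{(q_0+1)/s}$. Then
each of the two sets contains a point at which the inner integral is
at most $\eta/15$. These points $x,y$ satisfy (\ref{eq3.2}).

Let $\phi\in C_c^\infty(B_2)$ be a cut-off function equal to 1 on
$B_1$. The function $v\mapsto\nu_v(\phi)$ is non-negative and
Lipschitz, with integral at most $\mu(B_2)$. Hence
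$\nu_v(B_1)\le C\mu(B_2)^{1/2}$ for all $v$. Let $\sqrt\ve$ be a
multiple of $\lambda^{n+1}$ small enough for Lemma \ref{lem3.2}, with
$\sqrt\ve\le\theta$. If $C\mu(B_2)^{1/2}\le\ve$, then $Z=\BR$, and
Lemma \ref{lem3.2} gives a unit vector $\xi$ with
$\osc_{[k,l]}\xi\cdot A\le C\theta$. For large $C_1$ this contradicts
(\ref{eq2.2}). Thus $\mu(B_2)\ge c\ve^2$, and $\ve^2$ is a constant
multiple of a power of $\eta$.
\end{proof}

We will use the following density theorem (see \cite[Theorem
2.56]{AFP}). If $\limsup_{r\rightarrow0}r^{-t}\mu(B_r(x))\ge b>0$ at
each point of a Borel set $E$, then $\HH^t(E)\le C_tb^{-1}\mu(E)$.

\begin{corollary}
\label{cor3.4} Let $q=q_1+p$ and $0<\eta\le1$.
\begin{enumerate}
\item[\rm(i)] If $V\Subset\Omega$ and
$\lambda<\dist(V,\partial\Omega)$, then
$|\{x\in V:\osc_{B_\lambda(x)}u\ge\eta\}|\le C\eta^{-q}\lambda$.
\item[\rm(ii)] $\HH^{n-1}(J_\eta)\le C\eta^{-q}\mu(J_\eta)$, and
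$J=\{x:\limsup_{r\rightarrow0}r^{1-n}\mu(B_r(x))>0\}$.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) Let $\rho=C_1\eta^{-p}\lambda$. If
$\rho\ge\frac12\dist(V,\partial\Omega)$, the estimate is trivial.
Otherwise $\int_V\mu(B_\rho(x))\,dx\le C\rho^n$, and we apply Lemma
\ref{lem3.3} and Chebyshev's inequality.
\smallskip\\
(ii) This follows from Lemma \ref{lem3.3}, the density theorem and
(\ref{eq2.5}).
\end{proof}

The second assertion of (ii) is the continuity theorem of \cite{Si}.

\section{Equations close to the Burgers equation}
\label{sec4}

In this section $M\ge1$ is fixed, $\Gamma$ is defined by
(\ref{eq1.3}) and $\|\cdot\|$ is the norm of $C^{n+3}(I)$.

Let $w_i=1-i/(n+1)$, $i=1,\dots,n$. The vectors $\Gamma'(w_i)$ form a
basis of $\BR^n$, and so do the vectors $\Gamma'(w_i-1)$. We fix
$K=K(n)$ so large that for either basis the lengths of the $n$
components of any $h\in B_4$ add up to less than $K/2-2$. It will be
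important that $K$ does not depend on $M$.

\begin{definition}
We say that a solution $u$ in $B_K$ is $\delta$-normalized if its
flux satisfies $\|A-\Gamma\|\le\delta$ and the interval
$[\inf_{B_1}u,\sup_{B_1}u]$ contains $[0,1]$ or $[-1,0]$.
\end{definition}

Let $u_i$ be $\delta_i$-normalized, with $\delta_i\rightarrow0$. By
Lemma \ref{lem2.2}(i), a subsequence converges a.e. to a function
$U$, which is a solution in $B_K$ for the flux $\Gamma$. Along this
subsequence the corresponding measures satisfy
\begin{equation}
\label{eq4.1} \sup_{k\in\BR}|\nu^i_k(\phi)-\nu^U_k(\phi)|
\rightarrow0,\qquad\mu^i(\phi)\rightarrow\mu^U(\phi),\qquad
\phi\in C_c^\infty(B_K).
\end{equation}

\begin{lemma}
\label{lem4.2} There is $\delta=\delta(n,M)>0$ such that
$\mu(B_{K/2})\ge\delta$ for every $\delta$-normalized solution.
\end{lemma}
\begin{proof}
Otherwise we get a limit $U$ as above with $\mu^U=0$ in $B_{K/2}$. By
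(\ref{eq2.4}), all the measures $\nu_k^U$ vanish there. Dividing
(\ref{eq2.3}) by $l-k$ and letting $l\downarrow k$ we see that
\begin{equation}
\label{eq4.2} \Gamma'(k)\cdot\nabla\fch_{\{U>k\}}=0\quad\mbox{in }
B_{K/2},\quad k\in\BR.
\end{equation}
We may assume that $\inf_{B_1}u_i\le0$ and $\sup_{B_1}u_i\ge1$ for
all $i$; in the other case one uses the levels $w_i-1$. By Lemma
\ref{lem2.2}(ii), the sets $S^+=\{U>w_1\}\cap B_2$ and
$S^-=\{U<w_n\}\cap B_2$ have positive measure. Hence
$|(S^++h)\cap S^-|>0$ for some $h=\sum_mt_m\Gamma'(w_m)\in B_4$. On
the other hand, by (\ref{eq4.2}) and induction on $j$, for a.e.
$x\in S^+$ we have $U(x+\sum_{m\le j}t_m\Gamma'(w_m))>w_j$. For $j=n$
this is a contradiction.
\end{proof}

In the rest of this section we assume that $n\le4$. In the next three
lemmas we fix $v\in[-M,M]$ and $\sigma>0$, and put
\[
e=\Gamma''(v)-\sigma\Gamma^{(4)}(v).
\]
The constants may depend on $v$ and $\sigma$.

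\begin{lemma}
\label{lem4.3} There is $\kappa_0\in(0,1)$ with the following
property. Let $\|A-\Gamma\|\le\kappa_0$, $0<\eta\le\kappa_0$, and let
$k,j,l\in I$ satisfy $k+\eta\le j\le l-\eta$ and $|j-v|\le\kappa_0$.
If $|\xi|=1$ and the function $g=\xi\cdot(A-A(k))$ satisfies
\[
g\ge-\eta^{16}\mbox{ on }[k,l],\qquad|g(j)|\le\eta^{16},\qquad
|g(l)|\le\eta^{16},
\]
then $\xi\cdot e>0$.
\end{lemma}
\begin{proof}
In this proof the constants depend only on $M$. By Taylor's formula
for $g(j\pm\eta^8)$ we have $|g'(j)|\le C\eta^8$. Let $H$ be the cubic
Hermite interpolant of $g$ at the nodes $k,j,j,l$. By Newton's formula
its coefficients are bounded by $C\eta^6$. Put
\[
\Pi(w)=(w-k)(w-j)^2(l-w),\qquad t=-\xi\cdot\Gamma^{(4)}/24.
\]
Since $n\le4$, $t$ is a constant and $g^{(4)}=-24t+O(\kappa_0)$ on
$I$. By the formula for the interpolation error,
\begin{equation}
\label{eq4.3} g(w)-H(w)=(t+O(\kappa_0))\Pi(w),\quad w\in I.
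\end{equation}
At $w=(k+j)/2$ the left-hand side is at least $-C\eta^6$, while
$\Pi(w)\ge\eta^4/8$. Hence $t\ge-C\kappa_0$. By (\ref{eq4.3}), the
polynomials $\xi\cdot(\Gamma-\Gamma(k))$ and $t\Pi$ differ by
$O(\kappa_0)$ on $I$, and so do their coefficients. As $|\xi|=1$, for
small $\kappa_0$ this forces $|t|\ge c$, and therefore $t\ge c$. (For
$n\le3$ we have $t=0$, so the assumptions cannot be met.) Since
$\Pi''(j)>0$ and $|j-v|\le\kappa_0$,
\[
\xi\cdot e=t\Pi''(j)+O(\kappa_0)+24\sigma t\ge24\sigma c-C\kappa_0,
\]
which is positive for small $\kappa_0$.
\end{proof}

We decrease $\kappa_0$ so that (\ref{eq2.1}) holds with fixed
$p,\Lambda$ whenever $\|A-\Gamma\|\le\kappa_0$. In the next two lemmas
$u$ is a solution in $B_K$ for such a flux and $V\Subset B_K$. The
constants, and the required smallness of $r$, do not depend on $u$ or
$A$. We first show that a descent of $u$ in the direction $e$ rarely
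pauses near the level $v$.

\begin{lemma}
\label{lem4.4} There is $\gamma>0$ such that for small $r$ the set
$N_r(V)$ of all $x\in V$ with
\[
|u(x)-v|\le\kappa_0/2,\qquad u(x-re)>u(x)+3r^\gamma,\qquad
u(x+re)<u(x)-3r^\gamma
\]
has measure at most $Cr^{1+\gamma}$.
\end{lemma}
\begin{proof}
Put $b=2(n+2)(q+18)$, $\gamma=s/(35+2b)$ and
\[
\eta=r^\gamma,\qquad\rho=r\eta^{-17},\qquad\lambda=r\eta^{q+1},
\qquad\ve=\eta^b.
\]
Note that $\rho\rightarrow0$ as $r\rightarrow0$. Consider the following
conditions on $x\in V$.
\begin{enumerate}
\item[(a)] Each $z\in\{x-re,x,x+re\}$ is a Lebesgue point of $u$ and
$\osc_{B_\lambda(z)}u<\eta$.
\item[(b)] $\II(B_\rho(x))\le\ve^2\rho^{2n-1}$.
\end{enumerate}
By Corollary \ref{cor3.4}(i), (a) fails on a set of measure at most
$Cr\eta$. Let $V'\Subset B_K$ be a fixed neighbourhood of
$\overline V$. By Fubini's theorem and Lemma \ref{lem3.1},
\[
\int_V\II(B_\rho(x))\,dx\le|B_\rho|\int_{V'}
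\nu_{u(y)}(B_{2\rho}(y))\,dy\le C\rho^{2n+s}.
\]
Hence (b) fails on a set of measure at most
$C\rho^{1+s}\ve^{-2}\le Cr^{1+s}\eta^{-34-2b}=Cr\eta$. It is
therefore enough to show that no $x\in N_r(V)$ satisfies both (a) and
(b).

Suppose that $x$ does, and map $B_\rho(x)$ onto $B_1$ by a translation
and a dilation. By (b), the new solution satisfies (\ref{eq3.1}). The
three balls in (a) now have radius $\lambda'=\eta^{q+18}$, and
$\sqrt\ve=(\lambda')^{n+2}$. Thus for small $r$ the solution takes
values in $Z$ on all but an arbitrarily small fraction of each of
them. Let $l$ be the smallest element of $Z$ within $\eta$ of
$u(x-re)$, let $k$ be the largest element of $Z$ within $\eta$ of
$u(x+re)$, and let $j$ be any element of $Z$ within $\eta$ of $u(x)$.
Then $k+\eta\le j\le l-\eta$ and $|j-v|\le\kappa_0$. Moreover,
(\ref{eq3.2}) holds with $\lambda'$ in place of $\lambda$ at the
points $-\eta^{17}e$ and $\eta^{17}e$. Lemma \ref{lem3.2} gives a
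unit vector $\xi$ with $\xi\cdot e<0$ and with
$\delta\le C\eta^{17}\le\eta^{16}$. This contradicts Lemma
\ref{lem4.3}.
\end{proof}

\begin{lemma}
\label{lem4.5} Let $0<\kappa\le\kappa_0/2$. For small $r$, depending
also on $\kappa$,
\[
|\{x\in V:u(x)\ge v+\kappa,\ u(x+re)\le v-\kappa\}|\le
C\kappa^{-q}r\mu(J_\kappa)+Cr^{1+\gamma}.
\]
\end{lemma}
\begin{proof}
Let $r_i=2^{-i}r$ and $\ve_i=3\sum_{m=1}^ir_m^\gamma$. We assume that
$r$ is so small that $\ve_i\le\kappa/2$ for all $i$. Let $V'$ be as in
the previous proof. We discard the null set of those $x$ for which
one of the points $x+mr_ie$, $0\le m\le2^i$, is not a Lebesgue point.
We also discard $x$ if $x+mr_ie\in N_{r_i}(V')$ for some $i\ge1$ and
$0<m<2^i$. By Lemma \ref{lem4.4} the discarded set has measure at most
$C\sum_i2^ir_i^{1+\gamma}\le Cr^{1+\gamma}$.

Let $x$ be a remaining point of the set to be estimated. Starting
from $x_0=x$ we construct nested segments $[x_i,x_i+r_ie]$ such that
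\begin{equation}
\label{eq4.4} u(x_i)\ge v+\kappa-\ve_i,\qquad
u(x_i+r_ie)\le v-\kappa+\ve_i.
\end{equation}
The midpoint $z$ of the $i$-th segment is not in $N_{r_{i+1}}(V')$.
Hence at least one of the inequalities
\[
u(z)>v+\kappa,\qquad u(z)\ge u(x_i)-3r_{i+1}^\gamma,
\]
\[
u(z)<v-\kappa,\qquad u(z)\le u(x_i+r_ie)+3r_{i+1}^\gamma
\]
is true. In the first two cases we put $x_{i+1}=z$, and otherwise
$x_{i+1}=x_i$. This preserves (\ref{eq4.4}).

The endpoints of the segments are Lebesgue points, so by
(\ref{eq4.4}) their common limit lies in $J_\kappa$. Thus
$x\in J_\kappa-[0,r]e$. A ball of radius $t\le r$ moved along
$[0,r]e$ sweeps out a volume at most $Crt^{n-1}$. Therefore
$|J_\kappa-[0,r]e|\le Cr\HH^{n-1}(J_\kappa)$, and Corollary
\ref{cor3.4}(ii) completes the proof.
\end{proof}

\begin{proposition}
\label{prop4.6} Let $n\le4$. There is $\delta=\delta(n,M)>0$ such
that every $\delta$-normalized solution with $\II(B_K)\le\delta$
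satisfies $\mu(J_\delta\cap B_K)\ge\delta$.
\end{proposition}
\begin{proof}
Suppose that $u_i$ is a counterexample for $\delta=1/i$, and pass to
a limit $U$ as in (\ref{eq4.1}). By Lemma \ref{lem4.2}, $\mu^U\neq0$.
Hence the open set $G=\{w:\nu_w^U(B_K)>0\}\subset[-M,M]$ is not empty.
By (\ref{eq4.1}) and (\ref{eq2.4}), for every cut-off function
$\phi\in C_c^\infty(B_K)$,
\[
\int_{B_K}\nu^U_{U(y)}(\phi)\,dy
=\lim_{i\rightarrow\infty}\int_{B_K}\nu^i_{u_i(y)}(\phi)\,dy=0.
\]
Consequently $U\notin G$ a.e. Let $(k,l)$ be a component of $G$ and
let $E=\{U\ge l\}$. Then $\nu^U_k=\nu^U_l=0$ and $U\le k$ a.e. outside
$E$. By (\ref{eq2.3}),
\begin{equation}
\label{eq4.5} \nu_v^U=(\Gamma(v)-\Gamma(k))\cdot\nabla\fch_E,\quad
v\in[k,l],
\end{equation}
in the sense of distributions.

Fix $v\in(k,l)$, $\sigma>0$ and $\kappa\le\kappa_0/2$ with
$k<v-\kappa<v+\kappa<l$. We apply Lemma \ref{lem4.5} to $u_i$ and let
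$i\rightarrow\infty$. The first term on its right-hand side tends to
zero, so by Fatou's lemma, for $V\Subset B_K$ and small $r$,
\[
|\{x\in V\cap E:x+re\notin E\}|\le Cr^{1+\gamma}.
\]
Thus the negative part of $r^{-1}(\fch_E(\cdot+re)-\fch_E)$ tends to
zero in $L^1_{loc}$, which gives $e\cdot\nabla\fch_E\ge0$. Letting
$\sigma\rightarrow0$ we get $\Gamma''(v)\cdot\nabla\fch_E\ge0$ for
every $v\in(k,l)$. By (\ref{eq4.5}), for each test function
$\phi\ge0$ the function $v\mapsto\nu_v^U(\phi)$ is convex on $[k,l]$.
It is non-negative and vanishes at $k$ and $l$, so it vanishes
identically. This contradicts the inclusion $(k,l)\subset G$.
\end{proof}

\section{General equations}
\label{sec5}

We return to arbitrary $n\ge2$.

\begin{definition}
We say that $x\in\Omega$ is a H\"older point of $u$ if for some
$\alpha>0$ we have $\osc_{B_r(x)}u=O(r^\alpha)$ as $r\rightarrow0$.
The set of all other points of $\Omega$ is denoted by $\Sigma$.
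\end{definition}

\begin{theorem}
\label{th5.1} Assume that $A\in C^\infty(\BR;\BR^n)$ satisfies
\mbox{\rm(\ref{eq1.2})} and that $u$ is a bounded entropy solution of
\mbox{\rm(\ref{eq1.1})}.
\begin{enumerate}
\item[\rm(i)] The set $\Sigma$ has Hausdorff dimension at most $n-1$,
and $\mu(\Omega\setminus\Sigma)=0$.
\item[\rm(ii)] If $n\le4$, then $\mu(\Omega\setminus J)=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
We begin with the dimension of $\Sigma$. Let $0<\alpha\le1/(2p)$ and
$x\in\Sigma$. Then $\osc_{B_\theta(x)}u\ge\theta^\alpha$ for some
arbitrarily small $\theta$. Lemma \ref{lem3.3} with
$\eta=\theta^\alpha$ and $\rho=C_1\theta^{1-p\alpha}\le
C_1\sqrt\theta$ gives $\mu(B_\rho(x))\ge c\rho^{n-1+2q_1\alpha}$. By
the density theorem the dimension of $\Sigma$ is at most
$n-1+2q_1\alpha$, and we let $\alpha\rightarrow0$.

Both remaining assertions say that some subset of $\Omega\setminus J$
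is $\mu$-null, and the first four steps below are common to them. We
regard $\mu$ as an outer measure.
\smallskip\\
{\em Step 1. Localization.} The zeros of $W$ are isolated, so by
(\ref{eq2.6}) the points $x\notin J$ with $W(u(x))=0$ form a
$\mu$-null set. Every other point outside $J$ is the centre of a ball
in which $u$ takes values in a compact interval $I_0$ free of zeros of
$W$. Countably many of the concentric balls of half the radius cover
these points. After a dilation we may thus assume that $\Omega=B_2$
and that $u$ takes values in $I_0$, and consider only points of
$B_1\setminus J$. From now on the constants may depend on $A$ and
$I_0$, and $s$ is the exponent of Lemma \ref{lem3.1} for the flux $A$.
\smallskip\\
{\em Step 2. Scaling.} For $w\in I_0$ and $0<\Delta\le1$ define an
invertible linear map and a flux by
\[
L_{w,\Delta}z=\sum_{i=1}^nz_i\Delta^{i-1}A^{(i)}(w),\qquad
A_{w,\Delta}(v)=\Delta^{-1}L_{w,\Delta}^{-1}(A(w+\Delta v)-A(w)).
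\]
The norm of $L^{-1}_{w,\Delta}$ is at most $C\Delta^{1-n}$. Hence, by
Taylor's formula, $A_{w,\Delta}\rightarrow\Gamma$ in $C^{n+3}$ on
bounded intervals as $\Delta\rightarrow0$, uniformly in $w\in I_0$.
The columns of $L_{w,\Delta}^{-1}L_{w',\Delta}$ are the vectors
$A_{w,\Delta}^{(i)}((w'-w)/\Delta)$. Therefore there is $C_0=C_0(n)$
such that for small $\Delta$,
\begin{equation}
\label{eq5.1} L_{w',\Delta}B_1\subset C_0L_{w,\Delta}B_1\quad
\mbox{if }w,w'\in I_0,\ |w-w'|\le\Delta.
\end{equation}
It is also clear that
\begin{equation}
\label{eq5.2} \zeta^{n-1}L_{w,\Delta}B_1\subset
L_{w,\zeta\Delta}B_1\subset L_{w,\Delta}B_1,\quad0<\zeta\le1.
\end{equation}
For $x\in B_1\setminus J$ and $R>0$ we put
\[
X(z)=x+RL_{u(x),\Delta}z,\qquad Q(x,\Delta,R)=X(B_1),\qquad
\hat u=\Delta^{-1}(u\circ X-u(x)).
\]
Then $\hat u$ is an entropy solution for the flux $A_{u(x),\Delta}$.
Let $D=R^n|\det L_{u(x),\Delta}|$ and $m=\Delta^2D/R$. A change of
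variables gives
$\nu_{u(x)+\Delta k}(X(V))=\Delta DR^{-1}\hat\nu_k(V)$, and hence
\begin{equation}
\label{eq5.3} \mu(X(V))=m\hat\mu(V),\qquad
\II(X(V))=\Delta^{-1}Dm\,\hat\II(V).
\end{equation}
{\em Step 3. Choice of scales.} Let $C_2=1+2C_0$. From now on
$M=8C_2K$; this will be the bound for the rescaled solutions. Put
$\Delta_j=M^{-j}$. For large $j$ and $x\in B_1\setminus J$ let
\[
R_j(x)=\sup\{R\le\Delta_j:|u-u(x)|\le\Delta_j\mbox{ a.e. in }
Q(x,\Delta_j,R)\}.
\]
This supremum is positive, because $x\notin J$, and it is attained.
For $\beta\ge1$ we set
\[
F_j=\{R_j=\Delta_j\},\qquad
E_j^\beta=\{R_j\le\Delta_j^\beta,\ R_{j-1}\ge MR_j/2\}\setminus F_j.
\]
We claim that
\begin{equation}
\label{eq5.4} \{R_j\le\Delta_j^\beta\mbox{ for infinitely many }j\}
\subset\limsup_{j\rightarrow\infty}(F_j\cup E_j^\beta).
\end{equation}
Indeed, let $t_j=R_j(x)/\Delta_j^\beta$. If
$x\notin F_j\cup E_j^\beta$, then $t_j>1$ or
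$t_j>2M^{\beta-1}t_{j-1}\ge2t_{j-1}$. If this happens for all large
$j$, then $t_j>1$ for all large $j$.

Let $x\in E^\beta_j$, and define $\hat u$ with $\Delta=\Delta_j$ and
$R=2R_j(x)$. By (\ref{eq5.2}),
$Q(x,\Delta,MR/4)\subset Q(x,\Delta_{j-1},R_{j-1}(x))$, so
$|\hat u|\le M$ in $B_{M/4}$. Since $R_j(x)<\Delta_j$, we have
$\sup_{B_1}|\hat u|>1$. Furthermore, $\hat u$ has essential limit 0
at the origin. Thus, for any given $\delta>0$ and all large $j$, the
restriction of $\hat u$ to $B_K$ is $\delta$-normalized. By
(\ref{eq2.5}) and Lemma \ref{lem4.2},
\begin{equation}
\label{eq5.5} c\le\hat\mu(B_K)\le\hat\mu(B_{M/8})\le C.
\end{equation}
{\em Step 4. Covering.} Fix a large $j$ and write $\Delta=\Delta_j$.
All the ellipsoids used below lie in $B_{3/2}$. We divide
$B_1\setminus J$ into at most $C/\Delta$ groups according to the
interval $[i\Delta,(i+1)\Delta)$ containing $u(x)$. Suppose we are
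given a set $S\subset B_1\setminus J$ and bounded radii $r(x)>0$ such
that $|u-u(x)|\le M\Delta$ a.e. in $Q(x,\Delta,r(x))$ for $x\in S$. By
(\ref{eq5.1}), Vitali's selection procedure applied in each group
gives countably many points $x\in S$ with the following properties.
\begin{enumerate}
\item[(a)] The sets $Q(x,\Delta,r(x))$ with centres in the same group
are disjoint.
\item[(b)] Each point of $S$ lies in $Q(x,\Delta,C_2r(x))$ for some
selected $x$ of its own group.
\end{enumerate}
If two of the open sets $Q(x,\Delta,r(x))$ meet, then the values of
$u$ at their centres differ by at most $2M\Delta$. Hence, by (a), the
whole selected family has overlap bounded by a constant.

First take $S=F_j$ and $r(x)=\Delta/(2C_2)$. For $R=\Delta$ we have
$|\hat u|\le1$ in $B_1$, so by (\ref{eq2.5}) and (\ref{eq5.3}),
$\mu(Q(x,\Delta,\Delta/2))\le C\Delta|Q(x,\Delta,r(x))|$. Summing over
the selected points we get
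\begin{equation}
\label{eq5.6} \mu(F_j)\le C\Delta_j.
\end{equation}

Now take any $S\subset E^\beta_j$ and $r(x)=KR$, where $R=2R_j(x)$.
For a selected point $x$ we denote by $m_x$ the number $m$ of Step 2,
and we write
\[
Q_x=X(B_K),\qquad Q'_x=X(B_{M/8}),\qquad Q''_x=X(B_{M/4}).
\]
The sets $Q'_x$ cover $S$. By (\ref{eq5.3}), (\ref{eq5.5}) and the
bounded overlap of the sets $Q_x$,
\begin{equation}
\label{eq5.7} \mu(Q'_x)\le Cm_x,\qquad
\sum_xm_x\le C\sum_x\mu(Q_x)\le C.
\end{equation}
We call $x$ good if $\hat\II(B_{M/4})\le\Delta^{s/2}$, and bad
otherwise. We claim that
\begin{equation}
\label{eq5.8} \sum_{x\ {\rm bad}}m_x\le C\Delta^{s/2}.
\end{equation}
Consider the bad points of one group for which
$2^{-i-1}<R\le2^{-i}$, and let $w$ be the value of $u$ at one of them.
By (a), (\ref{eq5.1}) and comparison of volumes, their sets $Q''_x$
have bounded overlap. Moreover,
$Q''_x-Q''_x\subset O:=C_0M2^{-i}L_{w,\Delta}B_1$ and $|O|\le CD$.
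Summing over these points and using (\ref{eq5.3}) and Lemma
\ref{lem3.1} we obtain
\[
c\Delta^{s/2-1}|O|\sum m_x\le\sum\II(Q''_x)\le
C\int_{B_{3/2}}\nu_{u(y)}(y+O)\,dy\le C|O|2^{-is}.
\]
Since $2^{-i}\le4\Delta$ and there are at most $C/\Delta$ groups,
(\ref{eq5.8}) follows.
\smallskip\\
{\em Proof of \mbox{\rm(i)}.} For $\beta\ge1$ let
$\ve=s/(8n(n+\beta+1))$. Given $\beta$ and $j_0$, let $H$ be the set
of all $x\in B_1\setminus J$ such that
\[
R_j(x)\ge\Delta_j^{\beta+\ve}\mbox{ for all }j\ge j_0,\qquad
R_j(x)\le\Delta_j^{\beta}\mbox{ for infinitely many }j.
\]
Since $Q(x,\Delta,R)\subset B_{CR}(x)$, at a H\"older point the number
$\beta_x=\limsup_j\log R_j(x)/\log\Delta_j$ belongs to $[1,\infty)$.
Such a point lies in $H$ for a suitable $j_0$ if we take $\beta=1$
when $\beta_x=1$, and a rational $\beta\ge1$ with
$\beta<\beta_x<\beta+\ve$ otherwise. It therefore suffices to prove
that $\mu(H)=0$.

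We apply Step 4 to $S=H\cap E_j^\beta$. Let $x$ be a good point, and
let $x'=X(z')$ be a point of $H\cap Q'_x$ in the same group as $x$.
Choose $j'\ge j$ such that $\zeta=\Delta_{j'}/\Delta$ lies in
$[\Delta^\ve/M,\Delta^\ve]$. By the definition of $H$,
$|u-u(x')|\le\zeta\Delta$ a.e. in
$Q(x',\zeta\Delta,(\zeta\Delta)^{\beta+\ve})$. By (\ref{eq5.1}),
(\ref{eq5.2}) and the inequality $R\le2\Delta^\beta$, the preimage of
this set under $X$ contains the ball with centre $z'$ and radius
\[
C_0^{-1}\zeta^{n-1}(\zeta\Delta)^{\beta+\ve}/R\ge
c\Delta^{\ve(n+\beta+1)}=c\Delta^{s/(8n)}.
\]
Hence $|\hat u-\hat u(z')|\le\zeta$ on a subset of $B_{M/4}$ of
measure at least $c\Delta^{s/8}$. As $x$ is good, this subset contains
a point $y$ with $\hat\nu_{\hat u(y)}(B_{M/4})\le C\Delta^{3s/8}$. Fix
a cut-off function $\phi\in C_c^\infty(B_{M/4})$ equal to 1 on
$B_{M/8}$. By (\ref{eq2.4}), $\hat u(z')$ belongs to
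\[
Y=\{k\in[-M,M]:\hat\nu_k(\phi)\le C\Delta^\ve\}.
\]
From (\ref{eq2.6}) and (\ref{eq5.3}) it now follows that the set of
all such points $x'$ has $\mu$-measure at most $C\Delta^\ve m_x$.
Combining this with (b), (\ref{eq5.7}) and (\ref{eq5.8}) we get
\[
\mu(H\cap E_j^\beta)\le C\Delta_j^\ve+C\Delta_j^{s/2}.
\]
By (\ref{eq5.4}), (\ref{eq5.6}) and the Borel-Cantelli lemma,
$\mu(H)=0$.
\smallskip\\
{\em Proof of \mbox{\rm(ii)}.} We apply Step 4 to $S=E^1_j$. Let
$\delta$ be the constant of Proposition \ref{prop4.6}, and let
\[
G_j=\{y\in B_{3/2}:\delta\Delta_j\le\omega(y)\le2M\Delta_j\}.
\]
If $j$ is large and $x$ is good, then Proposition \ref{prop4.6}
applies to $\hat u$. Since $\omega\le2M\Delta_j$ in $Q_x$, it gives
$\mu(Q_x\cap G_j)\ge\delta m_x$. Hence, by (\ref{eq5.7}),
(\ref{eq5.8}) and the bounded overlap of the sets $Q_x$,
\[
\mu(E^1_j)\le C\mu(G_j)+C\Delta_j^{s/2}.
\]
Each point belongs to a bounded number of the sets $G_j$, so
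$\sum_j\mu(G_j)\le C\mu(B_{3/2})<\infty$. Together with (\ref{eq5.6})
this shows that $\sum_j\mu(F_j\cup E^1_j)<\infty$. For $\beta=1$ the
left-hand side of (\ref{eq5.4}) is all of $B_1\setminus J$. By the
Borel-Cantelli lemma, $\mu(B_1\setminus J)=0$.
\end{proof}
\medskip

To derive the formula for the entropy production we need the structure
theorem of \cite{DOW}. It applies when $\{v:\xi\cdot a(v)=0\}$ is a
null set for each $\xi\neq0$, hence under (\ref{eq1.2}). It says that
$J$ is countably $\HH^{n-1}$-rectifiable and that at $\HH^{n-1}$-a.e.
$x\in J$ the functions $u(x+r\,\cdot)$ converge in $L^1_{loc}$, as
$r\rightarrow0$, to a function equal to constants $u^\pm(x)$ on the
half-spaces $\{z:\pm z\cdot{\bf n}(x)>0\}$, where ${\bf n}(x)$ is the
unit normal to $J$.

\begin{corollary}
Let the assumptions of Theorem \ref{th5.1} hold with $n\le4$. Then
\mbox{\rm(\ref{eq1.4})} holds for every $\Phi\in C^2(\BR)$ and every
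$\Psi$ with $\Psi'=\Phi'A'$.
\end{corollary}
\begin{proof}
We have $\dv\Psi(u)=-\int\Phi''(k)\nu_k\,dk$, so
$|\dv\Psi(u)|\le C\mu$. By Theorem \ref{th5.1} and (\ref{eq2.5}),
$\mu$ is absolutely continuous with respect to $\HH^{n-1}|_J$. At
$\HH^{n-1}$-a.e. point of the rectifiable set $J$ the density of
$\dv\Psi(u)$ is obtained by blow-up, and by the structure theorem it
equals $(\Psi(u^+)-\Psi(u^-))\cdot{\bf n}$.
\end{proof}

\begin{corollary}
Under the same assumptions, if $V\subset\Omega$ is open and
$\HH^{n-1}(J\cap V)=0$, then $\mu(V)=0$ and $u$ is continuous in $V$.
\end{corollary}
\begin{proof}
The first assertion follows from Theorem \ref{th5.1} and
(\ref{eq2.5}), and then the second from Corollary \ref{cor3.4}(ii).
\end{proof}

We end with some remarks on the assumptions. The restriction $n\le4$
enters only through Lemma \ref{lem4.3}, where we use the fact that a
polynomial of degree at most four with zeros $k,j,j,l$ is determined
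up to a factor. In higher dimensions a planar shock can split at the
level $j$ in many ways. We do not know whether repeated splitting can
produce dissipation on $\Sigma\setminus J$, so part (ii) of Theorem
\ref{th5.1} remains open for $n\ge5$.

Condition (\ref{eq1.2}) provides the power rates which we sum over
scales, and our proof does not cover genuinely nonlinear fluxes of
infinite type. Finally, the sign of $\nu_k$ is essential in Lemmas
\ref{lem3.1} and \ref{lem3.2}. For this reason our results do not
extend directly to weak solutions with signed entropy production,
which are also considered in \cite{DOW}.

\end{document}
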